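\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\f}[1][p]{\mathbb{F}_{#1}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\Ess}{\operatorname{Ess}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coroll}[theorem]{Corollary}
\newcommand{\stopproof}{\hfill\rule{5pt}{5pt}}
\newenvironment{proof}{\begin{trivlist}\item[\hskip\labelsep{\bf Proof:}]}%
{\stopproof\end{trivlist}}

\title{Chern Classes and the Essential Ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A mod-$p$ cohomology class of a finite $p$-group is essential if it restricts
to zero on every proper subgroup.  M\`ui and Marx conjectured that the product
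of two essential classes vanishes unless the group is elementary abelian, and
Green found a counterexample of order~$64$.  For every $N\geq2$ and every prime
$p>5N$, we construct a group of class two and exponent~$p$ having an essential
class whose $N$th power is non-zero.  So the conjecture fails at all primes
$p\geq11$, and it cannot be repaired by replacing two with a larger constant.
We also answer a question of Adem on the Eilenberg--Moore spectral sequence of
a central extension.
\end{abstract}

\paragraph{Introduction}
Many calculations in the cohomology of a finite $p$-group~$G$ proceed by
restriction to proper subgroups.  The classes which escape this method form
the essential ideal $\Ess(G)$.  It is non-zero whenever all elements of
order~$p$ are central (see~\cite{Adem-Karagueuzian}), and its non-vanishing
forces the depth of the cohomology ring to equal the rank of the centre
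(see~\cite{Carlson}).  Quillen's theorem~\cite{Quillen-Venkov} shows that
$\Ess(G)$ is nilpotent unless $G$~is elementary abelian, but gives no uniform
bound for its degree of nilpotency.

The \emph{essential conjecture} of M\`ui and Marx (see \cite{Marx},
\cite{Green}) asserts that $\Ess(G)^2=0$ whenever $G$~is not elementary
abelian.  Minh~\cite{Minh} proved that $x^p=0$ for each essential class~$x$ of
such a group, and Pakianathan and Yal\c{c}{\i}n~\cite{Pakianathan-Yalcin}
related the conjecture to actions on graphs.  Green~\cite{Green} then
disproved it for $p=2$, using the Sylow $2$-subgroup of $SU_3(4)$.  This left
open the case of odd primes, and the question whether some fixed higher power
of the essential ideal always vanishes.  We know of no earlier counterexample
of odd order, and of no earlier non-zero product of three essential classes
outside the elementary abelian case.

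In this paper we show that no fixed power suffices.
Theorem~\ref{thm:main} provides, for $N\geq2$ and $p>5N$, a non-abelian
$p$-group with an essential class~$x$ such that $x^N\neq0$.  In particular
the conjecture is false for all $p\geq11$, and Minh's bound has the correct
order of magnitude.  The primes $3$, $5$ and~$7$ are not covered, and we do not
decide whether there is a bound depending on~$p$ alone.

The elementary abelian case suggests where to look.  There the top Dickson
invariant is, up to sign, the product of the first Chern classes of all
non-trivial one-dimensional representations.  It is essential because each
maximal subgroup kills one of its factors.  In any other $p$-group this
product is nilpotent, and we need a much shorter class which is still
divisible by every first Chern class.

Our construction resembles a device in the work of Green and Leary on extraspecial
groups.  In \cite[Proposition~18]{Green-Leary} they make a Chern class agree
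with a Dickson invariant in first Chern classes, by raising it to a $p$-power
and multiplying by a cut-off factor which vanishes wherever the two disagree.
We arrange that \emph{all} first Chern classes agree, up to non-zero scalars,
after taking $p$th powers and multiplying by a cut-off factor~$y$.  Their
common value is then essential.  Our groups are fibre products of groups of
extraspecial type, and $y$~is found from the relations which lead, for a single
extraspecial group, to those of Tezuka and Yagita~\cite{Tezuka-Yagita}.

Green and Leary verify their identities by Quillen's theorem, which cannot see
essential classes.  We use Steenrod operations to prove that classes vanish,
and a filtration of the cochain complex to prove that they do not.  The
filtration refines that of May~\cite{May}.  The use of Frobenius eigenvectors
and of $p$-adic digits goes back to Quillen~\cite{Quillen:GL} and to Cline,
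Parshall, Scott and van der Kallen~\cite{CPSvdK}.

The paper is organised as follows.  We first associate a $p$-group to a
circulant graph, and derive relations involving its first Chern classes.
A suitable graph then yields $N$~essential classes in
Proposition~\ref{prop:essential}.  Proposition~\ref{prop:criterion} reduces
the non-vanishing of their product to a count of monomials, which is carried
out in Lemma~\ref{lem:count}.  Finally, Theorem~\ref{thm:EM} shows that
central extensions can satisfy relations which Steenrod operations do not
explain.  This answers the question, posed in \cite[\S4]{Adem}, whether the
Eilenberg--Moore spectral sequence of a central extension of elementary
abelian groups can fail to collapse.

\paragraph{A theorem of Minh}
Write $\rmH^*(G)$ for $\rmH^*(G,\f)$.  The following result is quoted for
comparison, and is used only in Corollary~\ref{cor:height}.

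\begin{theorem}
\label{thm:Minh}
{\em (Minh~\cite{Minh})}
Let $G$ be a finite $p$-group which is not elementary abelian.  Then $x^p=0$
for every essential class $x\in\rmH^*(G)$.
\stopproof
\end{theorem}

It will be convenient to take coefficients in a finite field~$k$ of
characteristic~$p$.  We have $\rmH^*(G,k)=k\otimes\rmH^*(G)$, and we extend
the Bockstein~$\beta$ and the Steenrod operations $k$-linearly.  As the
essential ideal is an intersection of kernels of restriction maps, the
essential classes in $\rmH^*(G,k)$ are the elements of $k\otimes\Ess(G)$.

\begin{lemma}
\label{lem:descent}
Let $N<p$, and let $x_1,\dots,x_N\in\rmH^*(G,k)$ be essential classes of the
same even degree, with non-zero product.  Then there is a class $x\in\Ess(G)$
of that degree such that $x^N\neq0$.
\end{lemma}

\begin{proof}
Expanding in a basis of $k$ over~$\f$, we may assume that each~$x_i$ lies
in~$\Ess(G)$.  These classes commute, and so
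\[
N!\,x_1\cdots x_N=\sum_{T\subseteq\{1,\dots,N\}}(-1)^{N-|T|}
\Bigl(\sum_{i\in T}x_i\Bigr)^N .
\]
The left hand side is non-zero, hence so is one of the summands.
\end{proof}

\paragraph{Groups from graphs}
Until further notice $p$~is odd.  Let $d$ be an odd positive integer, and
$k=\f[p^d]$.  Let $\Sigma$ be a proper subset of $\z/d$ with $0\in\Sigma$ and
$\Sigma=-\Sigma$.  Call $s,t\in\z/d$ \emph{adjacent} if $s-t\notin\Sigma$.
Form a set~$\Gamma$ by choosing one element from each pair $\{\gamma,-\gamma\}$
outside~$\Sigma$.  Every edge of the graph is then uniquely of the form
$\{s,s+\gamma\}$ with $\gamma\in\Gamma$.

Define $G=G(d,\Sigma)$ to be the set $k\times k^\Gamma$, with multiplication
\[
\bigl(v,(w_\gamma)\bigr)\bigl(v',(w'_\gamma)\bigr)
=\bigl(v+v',(w_\gamma+w'_\gamma+v\,v'^{\,p^\gamma})\bigr)\;.
\]
The correction term is $\f$-bilinear.  So $G$~is a group of exponent~$p$, and
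$Z=k^\Gamma$ is a central subgroup with quotient~$k$.  Define coordinate
functions $G\rightarrow k$ by
\[
u_s=v^{p^s}\quad\text{and}\quad w_{st}=w_\gamma^{p^s}\;,
\quad\text{where $s\in\z/d$, $\gamma\in\Gamma$ and $t=s+\gamma$.}
\]
For $g,g'\in G$ they satisfy
\begin{equation}
\label{eqn:law}
\begin{aligned}
u_s(gg')&=u_s(g)+u_s(g')\;,\\
w_{st}(gg')&=w_{st}(g)+w_{st}(g')+u_s(g)u_t(g')\;.
\end{aligned}
\end{equation}
In particular, $u_s$ may be regarded as a class in $\rmH^1(G,k)$.

\begin{lemma}
\label{lem:group}
The commutator subgroup of~$G$ is~$Z$.  The maximal subgroups of~$G$ are the
kernels of the homomorphisms
\[
\lambda_c=\sum_{s\in\z/d}c^{p^s}u_s\colon G\rightarrow\f\;,
\qquad c\in k^\times .
\]
If $s$ and~$t$ are adjacent, then $u_su_t=0$ in $\rmH^2(G,k)$.
\end{lemma}

\begin{proof}
Any $\f$-linear form on~$Z$ is a $k$-linear combination of the~$w_{st}$.
The value of~$w_{st}$ on the commutator of $g$ and~$g'$ is
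$u_s(g)u_t(g')-u_s(g')u_t(g)$.  As the~$u_s$ are linearly independent, so are
these functions of~$(g,g')$.  Hence no non-zero form kills all commutators,
and $[G,G]=Z$.  The non-zero homomorphisms $G\rightarrow\f$ are therefore the
maps $\operatorname{Tr}(cv)=\lambda_c$.  The last assertion holds because, by
(\ref{eqn:law}), the coboundary of~$w_{st}$ is $-u_su_t$.
\end{proof}

\paragraph{Chern classes}
Embed $\f$ in $\mathbb{C}^\times$.  Then $\lambda_c$ becomes a one-dimensional
representation, with mod-$p$ first Chern class~$\beta\lambda_c$.  Setting
$z_s=\beta u_s$, we have
\begin{equation}
\label{eqn:chern}
\beta\lambda_c=\sum_{s\in\z/d}c^{p^s}z_s\;.
\end{equation}
Note that every coefficient in this sum is non-zero.  Let $W(X,Y)$ denote the
integral polynomial $\bigl((X+Y)^p-X^p-Y^p\bigr)/p$.

\begin{lemma}
\label{lem:z}
For every $s$ we have $P^1z_s=z_{s-1}^p$.  Up to sign, $z_s$~is represented by
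the cocycle $(g,g')\mapsto W\bigl(u_{s-1}(g),u_{s-1}(g')\bigr)$.
\end{lemma}

\begin{proof}
Write $v=\sum a_ib_i$, where the~$b_i$ are a basis of $k$ over~$\f$ and the
$a_i$ are the coordinates, viewed as classes in $\rmH^1(G)$.  Then
$z_s=\sum b_i^{p^s}\beta a_i$, and
\[
P^1z_s=\sum b_i^{p^s}(\beta a_i)^p
=\Bigl(\sum b_i^{p^{s-1}}\beta a_i\Bigr)^p=z_{s-1}^p\;.
\]
The Witt vectors of length two over~$k$ form a free $\z/p^2$-module, and so
may be used to compute~$\beta$.  Teichm\"uller representatives satisfy
$[a^p+b^p]=([a]+[b])^p$ in this ring, whence
$[a^p]+[b^p]-[a^p+b^p]=-p\,W(a,b)$.  Now take $a=u_{s-1}(g)$ and
$b=u_{s-1}(g')$.
\end{proof}

The next result is our source of cut-off factors.

\begin{prop}
\label{prop:cutoff}
Suppose that $t$ is adjacent to both $a$ and~$b$.  Then
\[
u_au_b\,z_t=0\quad\text{and}\quad u_au_b\,z_{t-1}^p=0
\quad\text{in $\rmH^*(G,k)$.}
\]
\end{prop}

\begin{proof}
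Apply $\beta$ to the relation $u_au_t=0$, and then apply~$P^1$.  Since $P^1$
vanishes on classes of degree one, we obtain
\[
u_az_t=z_au_t\quad\text{and}\quad u_az_{t-1}^p=z_{a-1}^pu_t\;.
\]
Multiplication by~$u_b$ kills both right hand sides.
\end{proof}

\paragraph{A choice of graph}
Fix $N\geq2$ and a prime $p>5N$.  Put
\[
e=N(2p+4)\;,\quad L=2e\;,\quad M=2L+1\;,\quad d=10^{4N+1}M+1\;.
\]
Let $D=\{10^iM : 1\leq i\leq 4N\}$ and $D_0=D\cup\{0\}$.  Define
$\Sigma\subset\z/d$ to consist of
\begin{itemize}
\item the integers of absolute value at most~$L$;
\item the differences $a-b$ with $a,b\in D_0$; and
\item the integers $\pm(a-1)$ with $a\in D$.
\end{itemize}
Say that two residues are \emph{near} if they differ by an integer of absolute
value at most~$L$.  By construction, two residues which are near are not
adjacent; no two elements of~$D_0$ are adjacent; and $0$~is not adjacent to
$a-1$ for any $a\in D$.  The residue $L+1$ is not in~$\Sigma$, and so
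$G=G(d,\Sigma)$ is defined and is not abelian.

\begin{lemma}
\label{lem:graph}
A residue $t\notin D\cup\{0,1\}$ is adjacent to all but at most two elements
of~$D$.
\end{lemma}

\begin{proof}
The integers $a+b-b'$ with $a,b,b'\in D_0$ are multiples of~$M$ lying between
$-d/4$ and~$d/4$.  If two of them are near the same residue then they are
equal.  By uniqueness of decimal expansions, they are even equal as formal
linear combinations of the elements of~$D$.

Suppose that $t$ is adjacent to none of three distinct elements
$a_1,a_2,a_3\in D$.  Each element of~$\Sigma$ is near a difference of elements
of~$D_0$.  So $t$~is near $a_i+b_i-b'_i$ for some $b_i,b'_i\in D_0$, and these
three formal combinations coincide.  Their common value has at most two
positive coefficients.  Therefore $b'_i=a_i$ for some~$i$, and $t$~is near an
element $b$ of~$D_0$.

Choose $j$ with $a_j\neq b$.  Then $t-a_j$ is an element of~$\Sigma$ which is
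near $b-a_j$.  If $b\in D$, the only such element is $b-a_j$ itself, and
$t=b$.  If $b=0$, the only such elements are $-a_j$ and $1-a_j$, and $t$~is
$0$ or~$1$.
\end{proof}

Partition $D$ into sets $D_1,\dots,D_N$ of size four.  For $1\leq i\leq N$,
define
\[
y_i=\prod_{a\in D_i}u_a\quad\text{and}\quad
x_i=y_iz_0^p\in\rmH^{2p+4}(G,k)\;.
\]

\begin{prop}
\label{prop:essential}
For every $c\in k^\times$ and every~$i$,
\begin{equation}
\label{eqn:patch}
y_i\bigl((\beta\lambda_c)^p-c^pz_0^p\bigr)=0\;.
\end{equation}
Consequently each~$x_i$ is essential.
\end{prop}

\begin{proof}
By (\ref{eqn:chern}), it is enough to show that $y_iz_s^p=0$ for all $s\neq0$.
If $s\notin D\cup\{1\}$, then $s$~is adjacent to two elements of~$D_i$ by
Lemma~\ref{lem:graph}.  So $y_iz_s=0$ by Proposition~\ref{prop:cutoff}.
If $s\in D\cup\{1\}$, then $s+1\notin D\cup\{0,1\}$, and the same two results
give $y_iz_s^p=0$.

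Equation~(\ref{eqn:patch}) shows that $x_i$ is a multiple of~$\beta\lambda_c$,
and so restricts to zero on the kernel of~$\lambda_c$.  By
Lemma~\ref{lem:group}, this accounts for every maximal subgroup.
\end{proof}

\paragraph{A filtration of the cochain complex}
We now need a way of showing that a monomial in the $u_s$ and~$z_s$ is
non-zero.  Let $C^j$ be the space of all functions $G^j\rightarrow k$, with
the usual coboundary~$\delta$.  Under pointwise multiplication, the coordinate
functions satisfy
\begin{equation}
\label{eqn:reduce}
u_s^p=u_{s+1}\quad\text{and}\quad w_{st}^p=w_{s+1,t+1}\;.
\end{equation}
Call a monomial in the coordinates of the $j$~arguments \emph{reduced} if all
its exponents are less than~$p$.  The functions $v^n$ with $0\leq n<p^d$ are
a basis for the functions $k\rightarrow k$.  Writing $n$ in base~$p$, we see
that the reduced monomials are a basis for~$C^j$.

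Consider the free commutative monoid on symbols~$\eps_s$, for $s\in\z/d$, and
write $|m|$ for the sum of the coefficients of an element~$m$.  The
\emph{content} of a monomial is the element of this monoid obtained by
counting $\eps_s$ for each factor~$u_s$, and $\eps_s+\eps_t$ for each
factor~$w_{st}$.  To \emph{split} an element is to replace one
summand~$\eps_s$ by~$p\eps_{s-1}$.  Write $m\leq m'$ if $m'$ arises from~$m$ by
a finite sequence of splittings.  This is a partial order, since each
splitting increases~$|m|$ by $p-1$.  Rewriting a monomial by one of the rules
(\ref{eqn:reduce}) makes its content strictly smaller.

Let $R$ be the graded commutative algebra
\[
R=\Lambda(u_s,w_{st})\otimes k[z_s,\tilde w_{st}]\;,
\]
where $u_s$ and~$w_{st}$ have degree one and the contents just given, and
where $z_s$ and~$\tilde w_{st}$ have degree two and contents $p\eps_{s-1}$ and
$p\eps_{s-1}+p\eps_{t-1}$ respectively.

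\begin{prop}
\label{prop:criterion}
Let $x\in R$ be a non-zero monomial in the $u_s$ and~$z_s$, of degree~$n$ and
content~$m$.  Suppose that no non-zero monomial of degree $n-1$ in~$R$ has
content $m'\geq m$.  Then the corresponding product in $\rmH^n(G,k)$ is
non-zero.
\end{prop}

\begin{proof}
Let $\delta_0$ be the operator on~$C^*$ obtained by omitting the term
$u_s(g)u_t(g')$ from (\ref{eqn:law}) when calculating the coboundary of a
reduced monomial.  It produces only reduced monomials, and it preserves both
the content and the number of $w$-factors.  Each term of $\delta-\delta_0$
has, after reduction, either strictly smaller content, or the same content and
fewer $w$-factors.

The complex $(C^*,\delta_0)$ is the cobar complex of a truncated polynomial
algebra of height~$p$ on primitive generators $u_s$ and~$w_{st}$.  For one
generator~$X$, the cohomology of this complex is the tensor product of an
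exterior algebra on~$X$ and a polynomial algebra on the class of~$W(X,X')$
(see \cite[I.4.27]{Jantzen}).  By the K\"unneth theorem, the cohomology of
$(C^*,\delta_0)$ is therefore~$R$.  Here $z_s$ and~$\tilde w_{st}$ are the
polynomial generators belonging to $u_{s-1}$ and~$w_{s-1,t-1}$, and contents
correspond.

The reduced monomials whose content does not satisfy $m'\geq m$ span a
subcomplex of $(C^*,\delta)$.  Let $Q$ be the quotient complex.  Filter~$Q$ by
the lexicographic order on the pairs consisting of~$|m'|$ and the number of
$w$-factors.  This filtration is finite in each degree, and the differential
on the associated graded complex is~$\delta_0$.  By hypothesis, none of its
layers has cohomology in degree $n-1$.  The bottom layer~$Q_0$ is spanned by
the monomials of content~$m$ with no $w$-factors.  It follows that
$\rmH^{n-1}(Q/Q_0)=0$, and so $\rmH^n(Q_0)\rightarrow\rmH^n(Q)$ is injective.

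Represent the product in $\rmH^n(G,k)$, up to sign, by the cup product of the
cocycles~$u_s$ and of the cocycles in Lemma~\ref{lem:z}.  The image of this
cocycle in~$Q$ lies in~$Q_0$, where it represents~$\pm x$.  So it is not a
coboundary in~$Q$, and hence not in~$C^*$.
\end{proof}

\paragraph{Counting}
Up to sign, $x_1\cdots x_N$ is the monomial $z_0^{pN}\prod_{a\in D}u_a$.  This
has degree~$e$, and its content is
\[
m=p^2N\eps_{-1}+\sum_{a\in D}\eps_a\;.
\]

\begin{lemma}
\label{lem:count}
Every non-zero monomial in~$R$ of content $m'\geq m$ has degree at least~$e$.
\end{lemma}

\begin{proof}
Suppose that such a monomial has degree less than~$e$.  The content of each
generator of~$R$ has size at most $p$~times its degree.  So $|m'|<pe$, and
$m'$ is obtained from~$m$ by fewer than $pe/(p-1)\leq L$ splittings.

For $b\in D_0$, call $\{b-j : 0\leq j\leq L\}$ the \emph{cluster} of~$b$, and
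give $b-j$ the \emph{mass}~$p^{-j}$.  The clusters are disjoint, and $m'$ is
supported on their union.  Splitting preserves mass.  So $m'$ has mass~$1$ in
the cluster of each $a\in D$, and mass~$pN$ in the cluster of~$0$.  Moreover,
$m'$ does not involve~$\eps_0$.

Call the subscripts of a generator of~$R$ its \emph{feet}.  A foot~$s$
contributes $\eps_s$ or~$p\eps_{s-1}$ to the content.  All feet of our monomial
lie in the clusters: a foot $a+1$ would contribute mass~$p$ to the cluster
of~$a$, and a foot~$1$ would contribute to~$\eps_0$.  Each foot therefore
contributes exactly its own mass.  If a generator has two feet then they are
adjacent.  Hence the factors of the monomial, counted with multiplicity, are of
three disjoint kinds.
\begin{enumerate}
\item[(0)]
Those with a foot at~$0$.  These have degree two, since $\eps_0$ does not
occur.  A second foot, if present, has the form $a-j$ with $a\in D$ and
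$j\geq2$.  So the total mass of such a factor is at most $1+p^{-2}$.
\item[(1)]
Those with a foot in~$D$.  A second foot is not in~$D_0$, and so the total mass
is at most $1+p^{-1}$.
\item[(2)]
The others, each of total mass at most $2p^{-1}$.
\end{enumerate}
Let $n_0$, $n_1$ and~$n_2$ be the numbers of factors of these kinds.  Put
$A=4N-n_1$ and $B=pN-n_0$; the masses of the clusters show that $A,B\geq0$.
The total mass is $4N+pN$, and $n_0\leq pN$.  Therefore
\begin{equation}
\label{eqn:mass}
p(A+B)\leq N+n_1+2n_2\;.
\end{equation}
The term~$N$ accounts for the second feet of factors of kind~(0).  It may be
omitted if $A=0$, for then the feet in~$D$ exhaust the mass of their clusters.

The degree of the monomial is at least $2n_0+n_1+n_2=e-A-2B+n_2$.  So
$n_2\leq A+2B-1$, and in particular $A$ and~$B$ are not both zero.
Substituting in (\ref{eqn:mass}) gives
\[
(p-1)A+(p-4)B\leq 5N-2\;.
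\]
If $A\geq1$, this forces $p<5N$.  If $A=0$, then $B\geq1$ and we have the
stronger inequality $(p-4)B\leq4N-2$, which forces $p\leq4N+2\leq5N$.  Both
conclusions contradict the choice of~$p$.
\end{proof}

\paragraph{Products of essential classes}
We can now prove the main result.

\begin{theorem}
\label{thm:main}
Let $N\geq2$, and let $p>5N$ be a prime.  Then there are a finite group~$G$ of
class two and exponent~$p$, and an essential class $x\in\rmH^{2p+4}(G,\f)$,
such that $x^N\neq0$.  In particular, $\Ess(G)^N\neq0$.
\end{theorem}

\begin{proof}
Take $G=G(d,\Sigma)$ as above.  The classes $x_1,\dots,x_N$ are essential by
Proposition~\ref{prop:essential}.  Their product is non-zero by
Proposition~\ref{prop:criterion} and Lemma~\ref{lem:count}.  Now apply
Lemma~\ref{lem:descent}.
\end{proof}

\begin{coroll}
\label{cor:height}
The essential conjecture is false for every prime $p\geq11$.  More precisely,
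let $h(p)$ be the largest~$h$ such that $x^h\neq0$ for some essential class~$x$
of a $p$-group which is not elementary abelian.  Then, for $p\geq11$,
\[
\left\lfloor\frac{p-1}{5}\right\rfloor\leq h(p)\leq p-1\;.
\]
\end{coroll}

\begin{proof}
Combine Theorems \ref{thm:main} and~\ref{thm:Minh}.
\end{proof}

\paragraph{Remark:}
The groups in Theorem~\ref{thm:main} are very large, and we have not tried to
minimise their order.  The degree $2p+4$ of the essential class does not
depend on~$N$.

\paragraph{Further relations}
One might hope to avoid the counting argument, by checking only that
$x_1\cdots x_N$ lies outside the ideal generated by the extension classes and
their images under Steenrod operations.  We finish by showing that such a
check is insufficient in general.  In this section $p$~is any prime.

Let $1\rightarrow Z\rightarrow P\rightarrow V\rightarrow1$ be a central
extension, with $Z$ and~$V$ elementary abelian $p$-groups.  It is classified
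by a map $BV\rightarrow K(Z,2)$.  Let $J\subseteq\rmH^*(V)$ be the ideal
generated by the images of the classes of positive degree.  The
Eilenberg--Moore spectral sequence for $\rmH^*(P)$ has
\[
E_2=\Tor_{\rmH^*(K(Z,2))}\bigl(\rmH^*(V),\f\bigr)\;,
\]
and its edge homomorphism is the map $\rmH^*(V)/J\rightarrow\rmH^*(P)$ induced
by inflation.  If the spectral sequence collapses at~$E_2$, then this map is
injective.

\begin{theorem}
\label{thm:EM}
For every prime~$p$ there is such an extension for which the kernel of
inflation is strictly larger than~$J$.  Its Eilenberg--Moore spectral sequence
therefore does not collapse at~$E_2$.  For $p=2$, one may take $P$ of
order~$2^{14}$.
\end{theorem}

\begin{proof}
Let $k=\f[p^2]$ and $n=2p-1$.  Take $P=k\times k^n\times k^n$, with
multiplication
\[
(u,v,w)(u',v',w')=(u+u',\,v+v',\,w+w'+uv')\;,
\]
and let $Z$ be the last factor.  We may work with coefficients in~$k$.  The
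coordinates $u$, $v_i$ and their Frobenius conjugates $\bar u$, $\bar v_i$ form
a basis of $\rmH^1(V,k)$, and the extension classes are spanned by the $uv_i$
and the~$\bar u\bar v_i$.  Put $\theta=\bar u\,v_1\cdots v_n$.

We first show that $\theta\notin k\otimes J$.  For odd~$p$, the ring
$\rmH^*(K(Z,2))$ is generated by the fundamental classes and by the images of
their Bocksteins under Steenrod operations.  So $k\otimes J$ lies in the ideal
generated by~$u$, the~$\bar v_i$ and the Bocksteins of all degree one classes.
This ideal does not contain~$\theta$.  For $p=2$, the generators of
$\rmH^*(K(Z,2))$ in degrees at most four are the fundamental classes and their
images under~$\Sq^1$.  We have
\[
\Sq^1(uv_i)=\bar u^2v_i+u\bar v_i^2\quad\text{and}\quad
\Sq^1(\bar u\bar v_i)=u^2\bar v_i+\bar uv_i^2\;.
\]
Modulo $u$ and the~$\bar v_i$, the ideal $k\otimes J$ therefore agrees in degree
four with that generated by the monomials $\bar u^2v_i$ and~$\bar uv_i^2$.  So
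it does not contain $\theta=\bar uv_1v_2v_3$.

It remains to show that $\theta$ inflates to zero.  Let $g\in P$ act on
$E=k^2$ by $(a,b)\mapsto(a+u(g)b,\,b)$, and let $\phi$ and~$\pi$ be the first
and second coordinates on~$E$.  Each $f_i=(w_i,v_i)$ is a $1$-cocycle
$P\rightarrow E$, and $\pi f_i=v_i$.  Let $\sigma_j\in(E^{\otimes n})^*$ be the
sum of all tensor products having $j$ factors~$\phi$ and $n-j$ factors~$\pi$.
Since $\phi\circ g=\phi+u(g)\pi$ and $\pi\circ g=\pi$, we have
\[
\sigma_p\circ g=\sum_{j=0}^p\binom{2p-1-j}{p-1}u(g)^{p-j}\sigma_j
=\sigma_p+\bar u(g)\sigma_0\;.
\]
Here the binomial coefficient is $1$ modulo~$p$ if $j$ is $0$ or~$p$, and is
divisible by~$p$ otherwise.  Thus $\bar u\,\sigma_0=0$ in
$\rmH^1\bigl(P,(E^{\otimes n})^*\bigr)$.  Pairing this class with
$f_1\cup\dots\cup f_n\in\rmH^n(P,E^{\otimes n})$ shows that $\theta=0$ in
$\rmH^*(P,k)$.
\end{proof}

\end{document}
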